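\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\q}{\mathsf q}
\newcommand{\T}{\mathsf T}
\newcommand{\I}{\mathsf I}
\newcommand{\sL}{\mathsf L}
\newcommand{\NT}{\mathbf N}
\newcommand{\VT}{\mathbf V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\codim}{codim}
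\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quantitative Oppenheim with an error term]{Quantitative Oppenheim conjecture with an error term for every isotropic $S$-arithmetic quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Han proved the quantitative Oppenheim conjecture for almost every isotropic $S$-arithmetic quadratic form of rank $3$ or $4$. We prove a formula with an error term that holds for every nondegenerate isotropic form of rank at least $3$. Outside at most eight explicit rational subspaces, the relative error is bounded by a negative power of a quantity that measures the distance from rational forms, times a logarithm in rank $3$ and in split rank $4$. There is a lower bound of the same shape, and the logarithm cannot be removed. In particular, the count has a uniform power-saving error term if and only if every local component of the form is Diophantine.
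\end{abstract}

\maketitle

\section{Introduction}

\subsection*{History}
Let $q$ be an irrational indefinite nondegenerate real quadratic form of rank $n\ge3$. Margulis \cite{Mar} proved that $q(\ZZ^n)$ is dense in $\RR$. By the work of Dani and Margulis \cite{DM} and of Eskin, Margulis and Mozes \cite{EMM}, the number of integral vectors in a large ball with value in a fixed interval is asymptotic to the corresponding volume, unless the signature is $(2,1)$ or $(2,2)$. In these two signatures the formula is known under a Diophantine condition, once finitely many rational subspaces are left out (\cite{EMM2}, \cite{Kim}; see also \cite{KO}). Error terms for individual real forms were obtained in \cite{BGHM} for $n\ge5$, in \cite{LMW2} for the forms of signature $(2,2)$ attached to flat tori, and in \cite{LMWY} for $n=3$.

Borel and Prasad \cite{BP} proved the $S$-arithmetic Oppenheim conjecture. Han, Lim and Mallahi-Karai \cite{HLM} obtained the asymptotic formula, without an error term, for irrational forms of rank at least $5$ and for those of rank $4$ that are nowhere split. Han \cite{Han} treated almost every form of rank $3$ or $4$. Power-saving error terms for almost every form followed in \cite{Han2} and \cite{GH}. These three metric results say nothing about a given form.

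\subsection*{Main statements}
Let $S$ be a finite set of places of $\QQ$ containing $\infty$; the prime $2$ is allowed. Let $\QQ_S=\prod_{p\in S}\QQ_p$ and let $\ZZ_S$ be the ring of $S$-integers. Throughout, $\q=(q_p)_{p\in S}$ is a collection of nondegenerate isotropic quadratic forms in $n\ge3$ variables. As in \cite{HLM}, we call $\q$ \emph{exceptional} if $n=3$, or if $n=4$ and some $q_p$ is split, that is, vanishes on a plane.

\vspace{0.08in}
\noindent\textbf{Notation.}
On vectors, $\|\cdot\|_p$ is the Euclidean norm if $p=\infty$ and the maximum norm otherwise. On quadratic forms it is the maximum norm of the coefficients. Fix $\Omega=\prod_p\Omega_p$, where $\Omega_\infty\subset\RR^n$ is a bounded convex neighborhood of $0$, and $\Omega_p\subset\QQ_p^n$ is a compact open neighborhood of $0$ for $p<\infty$. Let $\T=(T_p)$, with $T_\infty\ge1$ and $T_p\in p^{\ZZ_{\ge0}}$ for $p<\infty$, and put
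\[
|\T|=\prod_{p\in S}T_p,\qquad \T\Omega=T_\infty\Omega_\infty\times\prod_{p<\infty}T_p^{-1}\Omega_p .
\]
An $S$-interval $\I$ is a product of a real interval and $p$-adic balls. All $S$-intervals are assumed to lie in a fixed bounded set. Let $\VT(\T,\I)$ be the volume of $\{x\in\T\Omega:\q(x)\in\I\}$, and let $\NT(\T,\I)$ be the number of points of $\ZZ_S^n$ in this set.

We measure the distance of $\q$ from rational forms by
\[
\Delta_p(Q)=\min_{t\in\QQ_p}\|Q-tq_p\|_p,\qquad
\Theta(\T)=\min_{Q}\prod_{p\in S}\max\big(\|Q\|_p,\;T_p^2\Delta_p(Q)\big),
\]
where $Q$ runs over the nonzero integral quadratic forms. We have $1\le\Theta(\T)\le|\T|^2$. If $\q$ is irrational, then $\Theta(\T)\to\infty$ as $\min_pT_p\to\infty$.

A subspace $W$ is \emph{critical} if $n=3$ and $W$ is a line or a plane, or if $n=4$ and $W$ is a plane. For critical $W\subset\QQ_p^n$ of dimension $n-2$ put
\[
\theta_p(W)=\max\{|q_p(x)|_p:x\in W,\ \|x\|_p\le1\}.
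\]
For a plane in $\QQ_p^3$ put $\theta_p(W)=\theta_p(W^\perp)$, with the complement taken for $q_p$. For $W\subset\QQ^n$ let $d(W)$ be the covolume of $W\cap\ZZ^n$. If $\q$ is exceptional, define $\Lambda(\T)=\log(2|\T|)$ and
\[
\cE(\T,R)=\{W\subset\QQ^n\text{ critical}: d(W)\le R,\ \theta_p(W)\le RT_p^{-2}\text{ for all }p\in S\}.
\]
Otherwise put $\Lambda(\T)=1$ and $\cE(\T,R)=\emptyset$. Let $\NT_R(\T,\I)$ count those points counted by $\NT(\T,\I)$ that lie in no member of $\cE(\T,R)$.

\begin{theorem}\label{main}
There is $\kappa=\kappa(n,S)>0$ such that for every $\q$, all $\T$ and $\I$, and all $1\le R\le\Theta(\T)^\kappa$,
\[
\NT_R(\T,\I)=\VT(\T,\I)+O\big(\Lambda(\T)\,|\T|^{n-2}R^{-\kappa}\big).
\]
If moreover $R$ exceeds a constant depending on $\q$, then $\cE(\T,R)$ has at most four members of each dimension. The implied constant depends only on $\q$, $\Omega$ and the bounded set containing $\I$.
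\end{theorem}

For non-exceptional $\q$ this reads $\NT=\VT+O(|\T|^{n-2}\Theta(\T)^{-\kappa^2})$, which supplies an error term for the theorem of \cite{HLM}. For exceptional $\q$ the logarithm cannot be removed. Indeed, if every $q_p$ is $x_1x_3-x_2^2$, or every $q_p$ is $x_1x_4-x_2x_3$, then $\Theta$ is bounded, while $\T\Omega$ contains $\gg|\T|^{n-2}\log|\T|$ zeros in $\ZZ_S^n$. Up to the exponent, the dependence on $\Theta$ is also the right one.

\begin{proposition}\label{lower}
If $\max_pT_p/\Theta(\T)$ is sufficiently large in terms of $\q$ and $\Omega$, there are $\T'\le\T$ and an $S$-interval $\I$ in the unit ball of $\QQ_S$ with
\[
\NT(\T',\I)=0,\qquad \VT(\T',\I)\gg|\T|^{n-2}\Theta(\T)^{1-n}.
\]
\end{proposition}

Call $q_p$ \emph{Diophantine} if there is $M$ such that $\Delta_p(Q)\gg\|Q\|_\infty^{-M}$ for all nonzero integral $Q$.

\begin{corollary}\label{cor}
\begin{enumerate}
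\item Suppose that every $q_p$ is Diophantine. For each sufficiently small $\sigma>0$ and $R=|\T|^\sigma$, we have, uniformly in $\T$ and $\I$,
\[
\NT_R(\T,\I)=\VT(\T,\I)+O\big(|\T|^{n-2-\kappa\sigma/2}\big).
\]
\item Suppose that some $q_p$ is not Diophantine. For every $\sigma>0$ there are $\T$ with $|\T|$ arbitrarily large, and $\I$ in the unit ball, such that $\NT(\T,\I)=0$ and $\VT(\T,\I)\ge|\T|^{n-2-\sigma}$.
\item For almost every $\q$, the formula in \textup{(1)} holds with $\NT$ in place of $\NT_R$. The same is true if each $q_p$ has algebraic coefficients, is not proportional to a rational form, and satisfies $\theta_p(W)\ne0$ for all critical rational $W$.
\end{enumerate}
\end{corollary}

As all $T_p\to\infty$, the volume $\VT(\T,\I)$ is asymptotic to a constant times $\mathrm{vol}(\I)|\T|^{n-2}$ \cite[Proposition 1.2]{HLM}. Thus (3) gives the formula of \cite{Han}. It also applies to explicit forms, such as $q_\infty=q_7=x_1^2+x_2^2-\sqrt2\,x_3^2$ with $S=\{\infty,7\}$, and it only requires one of the $T_p$ to be large. We do not compute $\kappa$, and the best exponent is not determined here. For exceptional forms, Theorem \ref{main} is an asymptotic formula only when $\Theta(\T)$ exceeds a power of $\log|\T|$.

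The proof needs an effective equidistribution theorem at all places (Theorem \ref{equi}). For $S=\{\infty\}$ and $n=3,4$, theorems of this type are due to Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY} and to Lin \cite{Lin}; see \cite{LMY} for $S$-arithmetic forms of products of $\SL_2$. We follow the three steps of \cite{LMW}: a closing lemma, a gain of dimension, and the spectral gap argument of Venkatesh \cite{Ve}. Combining subcritical projection estimates with one supercritical estimate is an idea of B\'enard and He \cite{BH} and of Lin \cite{Lin}. Here the subcritical estimates come from a Harder--Narasimhan type submodularity argument (compare \cite{ABRS}), and the supercritical one from Kaufman's argument \cite{Ka}; both work over every $\QQ_p$. The analysis of the cusp builds on the inequalities of \cite{EMM} and the quasi-null subspaces of \cite{EMM2} and \cite{Kim}. The bound of four subspaces is as in \cite{Kim} and \cite{LMWY}.

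Section 2 contains estimates at one place, and Section 3 treats the space of lattices. We prove equidistribution in Section 4, bound the contribution of the cusp in Section 5, and prove the main statements in Section 6. The letters $c$ and $C$ denote positive exponents, small and large respectively, which may change from line to line. They depend only on $n$, $S$ and the auxiliary exponents in use. Implied constants may also depend on the data named in Theorem \ref{main}.

\section{Local estimates}

In this section we fix $p\in S$ and drop it from the notation. We often use the following standard fact. If $P$ is a polynomial over $\QQ_p$ of degree at most $k$ and norm $1$, then in any fixed ball
\begin{equation}\label{sublevel}
\mathrm{vol}\{|P|\le t\}\ll t^{1/k}.
\end{equation}
It follows from the one-variable case by restricting to the lines through a point where $|P|\gg1$.

\subsection{The orthogonal group}
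Choose a \emph{Witt basis} $e_1,\dots,e_n$, in whose coordinates $q=x_1x_n+q'(x')$ with $x'=(x_2,\dots,x_{n-1})$. We may take $q'$ from a finite list; this is why our exponents do not depend on $\q$. Let $H=\SO(q)$. For $r\in\QQ_p^{n-2}$ let $u(r)\in H$ be the element that preserves $x_1$ and sends $x'$ to $x'+x_1r$. Define $u^-(r)$ by exchanging the indices $1$ and $n$.

Put $b=2$ if $p=\infty$ and $b=p$ otherwise. A \emph{scale} is a number $L\in b^{\ZZ_{\ge0}}$, and $\hat L$ is the power of $b$ with $|\hat L|=L$. Set
\[
a_Lx=(\hat L^{-1}x_1,\,x',\,\hat Lx_n),\qquad\text{so that}\qquad a_Lu(r)a_L^{-1}=u(\hat Lr).
\]
Weights are taken with respect to $a_L$. Let $P^-\subset H$ be the stabilizer of the line through $e_1$. It is generated by the $u^-(r)$ and the centralizer of the $a_L$. Let $\cO=\{r:\max_i|r_i|\le1\}$, with the Haar measure $dr$ of total mass $1$. Put $\langle g\rangle=\max(\|g\|,\|g^{-1}\|)$.

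The group $\SL_n$ acts on the space $\cQ$ of quadratic forms by $g\cdot Q=Q\circ g^{-1}$. We have $\cQ=\QQ_pq\oplus\fr$, where $\fr$ is an irreducible $H$-module of dimension
\[
m=n(n+1)/2-1.
\]
It is the tangent space at $q$ to the hypersurface of forms with the same determinant as $q$. The $\fr$-component of $Q$ has norm $\asymp\Delta(Q)$. The weights $-2,\dots,2$ of $\fr$ have multiplicities $1$, $n-2$, $m-2n+2$, $n-2$, $1$. For $w\in\fr$, the weight $2$ coordinate of $u(r)\cdot w$ is
\[
\ell_r(w)=w(u(-r)e_1).
\]
This is a polynomial in $r$ of degree at most $4$, and it vanishes identically only if $w=0$.

The implicit function theorem gives two facts.
\begin{enumerate}
\item[(D1)] Let $g,g'\in\SL_n(\QQ_p)$ with $\langle g\rangle,\langle g'\rangle\le R$ and $\|q\circ g-q\circ g'\|\le\delta$. If $R^2\delta$ is small, then $g=hsg'$ with $h\in H$ and $\|s-1\|\ll R^2\delta$.
\item[(D2)] If $h\in H$ is close to $1$ and $r\in\cO$, then $u(r)h=h^-u(r^*)$ with $h^-\in P^-$. Both $h^--1$ and the $C^1$-norm of $r\mapsto r^*-r$ are $O(\|h-1\|)$.
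\end{enumerate}

\begin{lemma}\label{expand}
Let $w$ be a vector in an algebraic representation of $H$ that is not fixed by $H$. Then the projection of $u(r)w$ to the positive weight spaces does not vanish identically in $r$.
\end{lemma}

\begin{proof}
The kernel of the projection is $P^-$-invariant, and $P^-\{u(r)\}$ is Zariski dense in $H$. So otherwise the span of $Hw$ has no positive weight. Since $H$ acts on this span with determinant $1$, the $a_L$ act trivially on it. Their conjugates generate a Zariski dense subgroup of $H$, so $w$ is fixed.
\end{proof}

\subsection{Contraction of subspaces}
Put $\theta(W)=1$ if $W$ is not critical. If $n=4$ and $q$ is not split, then $\theta(W)\gg1$ for all $W$ by compactness.

\begin{lemma}\label{contract}
Let $0\ne W\subsetneq\QQ_p^n$ be represented by a unit vector $w\in\bigwedge^i\QQ_p^n$. For $3/4\le s\le2$ and every scale $L$,
\[
\int_\cO\|a_Lu(r)w\|^{-s}\,dr\ll L^{s-1}\big(1+L^2\theta(W)\big)^{-c}.
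\]
\end{lemma}

\begin{proof}
Write $\theta=\theta(W)$, and let $M(t)$ be the measure of the set of $r$ with $\|a_Lu(r)w\|\le t/L$. The weights of $\bigwedge^i\QQ_p^n$ are $0,\pm1$, so $M(t)=0$ unless $t\gg1$. The weight $1$ component of $u(r)w$ is a polynomial of degree at most $2$. It has norm $\gg1$, by Lemma \ref{expand} and compactness. Hence \eqref{sublevel} gives $M(t)\ll t^{1/2}L^{-1}$. We claim that also
\begin{equation}\label{fast}
M(t)\ll t^3L^{-1}(1+L^2\theta)^{-1/4}.
\end{equation}
A geometric mean of the two bounds gives $M(t)\ll t^{2/3}L^{-1}(1+L^2\theta)^{-c}$. The lemma follows by summing over dyadic $t$.

To prove \eqref{fast} we may assume that $L$ is large and $t\le L^{1/2}$. If $i=n-1$, we replace $W$ by $W^\perp$, using the $H$-isomorphism $\bigwedge^{n-1}\QQ_p^n\cong\QQ_p^n$. So let $i\le n-2$, and let $r$ be counted by $M(t)$. The map $a_Lu(r)$ shrinks vectors of the hyperplane $x_1=0$ by at most a bounded factor. Hence all its singular values on $W$ but one are $\gg1$, and the smallest is $\ll t/L$. So there is $x\in W$ with
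\[
x_1=1,\qquad\|x\|\ll1,\qquad r=-x'+O(t/L),\qquad|q(x)|\ll t^2/L^2 .
\]
The affine space $W\cap\{x_1=1\}$ has dimension $i-1$. If $i\le n-3$, this gives $M(t)\ll(t/L)^2$, which suffices. If $n=3$, it gives $M(t)\ll t/L$ and $L^2\theta\ll t^2$, which suffices too.

Let $i=n-2\ge2$. On the affine space, $q$ is a polynomial of norm $\asymp\theta$; for $n\ge5$ this holds because $q$ cannot vanish on $W$. The $(t/L)$-neighborhood in this space of the set of possible $x$ lies in $\{|q|\ll t^2/L^2+\theta t/L\}$. By \eqref{sublevel} its measure is $\ll t(1+L^2\theta)^{-1/4}$. Hence $M(t)\ll t^2L^{-1}(1+L^2\theta)^{-1/4}$.
\end{proof}

\subsection{Projections of measures}
Let $\lambda$ be a scale and let $\nu$ be a probability measure on a fixed ball of $\fr$. Let $Z$ have law $\nu$. All parameters $r$ below are uniform in a fixed ball, and independent of $Z$ and of each other. For random variables depending on $(\nu,\lambda)$, write $X\preceq Y$ if for every $\eps>0$ there is $c>0$ such that
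\[
\PP(X>Y+\eps)\ll_\eps\lambda^{-c}\quad\text{uniformly in $\nu$ and $\lambda$.}
\]

On $\fr$ and its quotients we use nested partitions into cubes of side $b^{-k}$. For a discrete function $A$ of $Z$, let $\iota(A)$ be the value at $a=A(Z)$ of $-\log_\lambda\nu(A=a)$. We use three facts, each of which follows from Markov's inequality.
\begin{enumerate}
\item[(I1)] If $A$ determines $B$ up to $N$ choices, then $\iota(B)\le\iota(A,B)\preceq\iota(A)+\log_\lambda N$. Indeed, $\EE\lambda^{\iota(A,B)-\iota(A)}\le N$.
\item[(I2)] $\iota(A,B,D)+\iota(D)\preceq\iota(A,D)+\iota(B,D)$. Indeed, $\lambda$ to the power of the left side minus the right side has expectation at most $1$.
\item[(I3)] If $A$ is a cube, then replacing its mass by the mass of the cubes within a bounded number of steps from it changes $\iota(A)$ by an amount $\preceq0$. Indeed, the ratio of the masses has bounded expectation.
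\end{enumerate}
For a subspace $K\subset\fr$, let $f(K)$ be $\iota$ of the cube of side $\lambda^{-1}$ in $\fr/K$ that contains $Z$. By (I1) the choice of cubes is immaterial.

\begin{lemma}\label{proj}
\textup{(a)} If $K\subset\fr$ is $P^-$-invariant, then $f(u(-r)K)\succeq\frac{\codim K}{m}f(0)$.

\textup{(b)} If the support of $\nu$ has diameter at most $1$, then
\[
(m-1)f(\ker\ell_r)\succeq\mathfrak m(Z):=\min_{0\le x\le1}\big(-\log_\lambda\nu(B(Z,\lambda^{-x}))+(m-1)(1-x)\big).
\]
\end{lemma}

\begin{proof}
(a) A \emph{family} $\cK$ is a rational map $\omega\mapsto K_\omega$ from an affine space to a Grassmannian of $\fr$. Let $\cK^\cap$ and $\cK^+$ be the families $K_\omega\cap K_{\omega'}$ and $K_\omega+K_{\omega'}$, defined for generic $(\omega,\omega')$. Consider all families obtained from $r\mapsto u(-r)K$ by repeating these two operations. The image of each has $H$-invariant Zariski closure. Since $\fr$ is irreducible, a constant family among them is $0$ or $\fr$.

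Write $K_\omega$ as the kernel of a matrix with polynomial entries. By Cramer's rule there is a nonzero polynomial $P$ such that, for bounded parameters,
\[
\dist(w,K_\omega\cap K_{\omega'})\ll|P(\omega,\omega')|^{-1}\max\big(\dist(w,K_\omega),\dist(w,K_{\omega'})\big).
\]
By \eqref{sublevel}, $-\log_\lambda|P|\preceq0$. So (I1) and (I2) give
\[
f(K_\omega\cap K_{\omega'})+f(K_\omega+K_{\omega'})\preceq f(K_\omega)+f(K_{\omega'}).
\]

Put $g(K)=\frac{\codim K}mf(0)-f(K)$ and $e(\cK)=\inf\{t:g(K_\omega)\preceq t\}$. Then $|e(\cK)|\le m$, and $e=0$ for the constant families. The last display gives
\[
g(K_\omega)+g(K_{\omega'})\preceq e(\cK^\cap)+e(\cK^+).
\]
The two terms on the left are independent and identically distributed given $Z$. So $\PP(g(K_\omega)>t)^2$ is at most the probability that both exceed $t$, and therefore $2e(\cK)\le e(\cK^\cap)+e(\cK^+)$. If $e^*$ is the supremum of $e$ over our families, we obtain
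\[
e^*-e(\cK^\cap)\le2\big(e^*-e(\cK)\big).
\]
Unless $\cK$ is constant, $\cK^\cap$ consists of subspaces of smaller dimension. After at most $m$ steps we reach a constant family. Thus $e^*\le2^m(e^*-e(\cK))$ for every $\cK$, which forces $e^*\le0$.

(b) Take parameters $r_1,\dots,r_{m-1}$, and let $\partial$ be the derivative in the first coordinate of $r$. The forms $\ell_r$ span $\fr^*$, and $\ell_0,\partial\ell_0$ are linearly independent. Hence the polynomials
\[
P_i=\det(\ell_{r_1},\dots,\ell_{r_{m-1}},\partial\ell_{r_i}),\qquad1\le i\le m-1,
\]
are nonzero. Fix $\eps>0$. By \eqref{sublevel} we may restrict to parameters with all $|P_i|\ge\lambda^{-\eps}$.

Let $w$ be a unit vector. We claim that the probability that $|\ell_{r_i}(w)|\le\rho$ for all $i$ is then $\ll(\lambda^\eps\rho)^{m-1}$. We may assume that $\lambda^\eps\rho$ is small, and then $|\partial\ell_{r_i}(w)|\gg\lambda^{-\eps}$ for each $i$. A polynomial $P$ in one variable has a root, in the algebraic closure, within $\deg P\cdot|P(t)/P'(t)|$ of $t$. So each $r_i$ lies in a set of measure $\ll\lambda^\eps\rho$, which proves the claim.

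Let $A_i$ be the cube of side $\lambda^{-1}$ containing $\ell_{r_i}(Z)$. Given $Z$, the integral of $\lambda^{-\iota(A_1,\dots,A_{m-1})}$ over our parameters is
\[
\ll\lambda^{m\eps}\int\min\big(1,(\lambda\|w-Z\|)^{1-m}\big)\,d\nu(w)\ll\lambda^{m\eps}\log(2\lambda)\,\lambda^{-\mathfrak m(Z)}.
\]
By Markov's inequality and (I2), $\mathfrak m(Z)\preceq\iota(A_1,\dots,A_{m-1})\preceq\sum_i\iota(A_i)$. The terms $\iota(A_i)$ are independent and identically distributed given $Z$, so (b) follows as in (a).
\end{proof}

For $0<\beta<m$ put $\psi(\beta)=\min\big(1,\frac\beta{m-1}\big)-\frac\beta m>0$.

\begin{proposition}\label{box}
Suppose that $\nu(B(w,\rho))\le M\rho^\beta$ for all $w$ and all $\lambda^{-4}\le\rho\le1$. For each $\eps>0$ there is $c>0$ such that, outside an event of probability $O(\lambda^{-c})$,
\[
\nu\{w:\|a_\lambda u(r)\cdot(w-Z)\|\le\lambda^{-2}\}\le M\lambda^{-2\beta-\psi(\beta)+\eps}.
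\]
\end{proposition}

\begin{proof}
For $1\le k\le4$ let $\pi_k$ be the projection to the weights $\ge k-2$. Its kernel is $P^-$-invariant, and its rank $m_k$ is $m-1$, $m-n+1$, $n-1$, $1$ respectively. Let $B_k$ and $D_k$ be the cubes of side $\lambda^{-k}$ containing $\pi_k(u(r)\cdot Z)$ and $Z$. Put $I_k=\iota(D_k)$ and $t=\log_\lambda M$. Then $I_0\preceq0\preceq t$ and $I_k\succeq\beta k-t$. By (I3) it suffices to show that $\iota(B_1,\dots,B_4)\succeq2\beta+\psi(\beta)-t$.

The cube $D_{k-1}$ determines $B_1,\dots,B_{k-1}$ up to boundedly many choices. So (I2) and (I1) give
\[
\iota(B_1,\dots,B_k)-\iota(B_1,\dots,B_{k-1})\succeq\iota(B_k,D_{k-1})-I_{k-1}.
\]
Apply Lemma \ref{proj} to the measure $\nu$ conditioned on $D_{k-1}$ and rescaled to a unit cube. Use part (a) for $k\le3$ and part (b) for $k=4$. This gives
\[
\iota(B_1,\dots,B_4)\succeq\sum_{k=1}^3\frac{m_k}m(I_k-I_{k-1})+\frac{3\beta+\min(\beta,m-1)-t-I_3}{m-1}.
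\]
The coefficients of $I_1,I_2,I_3$ are nonnegative, since $m_1\ge m_2\ge m_3\ge2$. Inserting the bounds for the $I_k$ and using $m_1+m_2+m_3=2m-1$, we get $2\beta+\psi(\beta)-\frac{m-1}mt$.
\end{proof}

\section{The space of lattices}

Let $\Gamma=\SL_n(\ZZ_S)$ and let $X=\SL_n(\QQ_S)/\Gamma$, with its invariant probability measure. We identify $y=g\Gamma$ with the lattice $g\ZZ_S^n$ and call $g$ a \emph{lift} of $y$. Put $\langle g\rangle=\max_p\langle g_p\rangle$ and $|v|_S=\prod_p\|v\|_p$. At most $O(R^C)$ elements of $\Gamma$ have $\langle\gamma\rangle\le R$.

For a rational subspace $W$ of $y$ let $d(W)=|v_1\wedge\dots\wedge v_i|_S$, where $v_1,\dots,v_i$ is a basis of $W\cap y$. Let $\alpha_i(y)$ be the maximum of $1/d(W)$ over $\dim W=i$, with $\alpha_0=\alpha_n=1$, and let $\alpha=\max_i\alpha_i$. The vectors of $y$ that are integral at the finite places project to a unimodular lattice in $\RR^n$ with the same covolumes \cite[Section 3]{HLM}. The classical geometry of numbers, as in \cite{EMM} and \cite{HLM}, gives the following.
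\begin{enumerate}
\item[(L1)] We have $\alpha_i\gg1$ and $d(W\cap W')\,d(W+W')\le d(W)d(W')$. Every $y$ has a lift with $\langle g\rangle\ll\alpha(y)^C$.
\item[(L2)] Let $R\ge1$, and let $W$ be spanned by the $v\in y$ with all $\|v\|_p\le R$. Then both the number of these vectors and $\alpha(y)$ are $\ll R^C/d(W)$.
\item[(L3)] If all $\rho_p\ll1$, then $y$ has $\ll\alpha(y)\prod_p\rho_p$ nonzero vectors with all $\|v\|_p\le\rho_p$.
\item[(L4)] We have $\alpha\in L^2(X)$. The Siegel transform $\tilde f(y)=\sum_{0\ne v\in y}f(v)$ of a bounded compactly supported $f$ satisfies $\int_X\tilde f=\int_{\QQ_S^n}f$.
\end{enumerate}

\begin{lemma}\label{cramer}
Let $F\subset\QQ^N$ be the common kernel of linear forms $l_j$ whose coefficients lie in $\ZZ_S$ and have absolute value at most $R$ at each $p\in S$. Then $F$ has a basis of integral vectors of size $\ll R^C$. Moreover, with $F_p=F\otimes\QQ_p$, we have $\dist(\xi,F_p)\ll R^C\sup_j|l_j(\xi)|_p$ for $\xi\in\QQ_p^N$. Here $C$ also depends on $N$.
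\end{lemma}

\begin{proof}
Clear denominators and apply Cramer's rule with a nonzero minor $D$ of maximal order. It satisfies $|D|_p\ge|D|_\infty^{-1}\gg R^{-C}$.
\end{proof}

Until Section 6 we assume that $T_\infty$ is a power of $2$. Fix a Witt basis at each place, and let $a_\T$, $u(r)$, $\cO$ and $\mathsf H$ now denote the products over $S$. Choose $r\in\cO$ uniformly. Expanding in base $b$, write $r_p=\bar r_p+\hat T_p^{-1}r'_p$, where $\bar r_p$ consists of the leading digits and $r'$ is uniform in $\cO$. For $p=\infty$ we use the digits $\pm1$. Define the random lattices
\[
y_\T=a_\T u(r)\ZZ_S^n,\qquad z_\T=a_\T u(\bar r)\ZZ_S^n .
\]
They differ by a bounded element of $\mathsf H$. For $\T'\le\T$ we have
\begin{equation}\label{markov}
y_\T=a_{\T/\T'}u(r')z_{\T'},
\end{equation}
where $r'$ is uniform in $\cO$ and independent of all $z_{\T''}$ with $\T''\le\T'$. We also note that $\Theta(\T')\ge\Theta(\T)\,|\T/\T'|^{-2}$.

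\begin{lemma}\label{moment}
We have $\EE\,\alpha(y_\T)^{3/4}\ll1$. If $\q$ is not exceptional, then $\EE\,\alpha(y_\T)^{1+c}\ll1$.
\end{lemma}

\begin{proof}
We use the argument of \cite[Section 5]{EMM}. Let $s$ be the exponent in question. Consider steps $a_Lu(r)$ at a single place, with $L=b^k$ for a large fixed $k$. By Lemma \ref{contract}, such a step multiplies $d(W)^{-s}$ by $O(L^{-c})$ on average, for $0<\dim W<n$. Choose $K\ge2$ such that no step changes a covolume by more than a factor $K$.

Give a subspace of dimension $i$ the weight $K^{-3i(n-i)}/d(W)$, and let $f(y)$ be the largest weight. By (L1), the product of the weights of two distinct subspaces of the same dimension is at most $K^{-6}f(y)^2$. So at most one subspace of each dimension has weight $\ge K^{-2}f(y)$. Only these subspaces can have the largest weight after the step. Hence
\[
\int f(a_Lu(r)y)^s\,dr\ll L^{-c}f(y)^s+1,
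\]
with a constant independent of $k$. Take $k$ large and iterate, using \eqref{markov} and $f\asymp_k\alpha$.
\end{proof}

In particular, by (L1),
\begin{equation}\label{lift}
\PP(\text{$y_\T$ has no lift with $\langle g\rangle\le R$})\ll R^{-c}.
\end{equation}

For $y=g\Gamma$ let $\cQ(y)$ be the lattice of all $g\cdot Q$, where $Q$ has coefficients in $\ZZ_S$. Call $y$ \emph{$(p,R)$-trapped} if some nonzero $Q\in\cQ(y)$ satisfies
\[
|Q|_S\le R,\qquad\Delta_p(Q)\prod_{p'\ne p}\|Q\|_{p'}\le R^{-m}.
\]

\begin{lemma}\label{avoid}
If $R\le T_p$ and $R^{2m}\le\Theta(\T)$, then $y_\T$ is $(p,R)$-trapped with probability $\ll R^{-c}$. The same holds for any translate of $y_\T$ by bounded elements of $\mathsf H$.
\end{lemma}

\begin{proof}
We use the nondivergence theorem of Kleinbock and Tomanov \cite[Section 9]{KT} in the following form. Let $h(r)\in\SL_N(\QQ_S)$ have components that are polynomials of bounded degree in $r_p$. Suppose that $\sup_{r\in\cO}|h(r)w|_S\gg1$ for all nonzero decomposable $w\in\bigwedge^j\ZZ_S^N$ and all $j$. Then the set of $r\in\cO$ for which $h(r)\ZZ_S^N$ has a nonzero vector with $|v|_S\le t$ has measure $\ll t^c$.

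Let $D$ act on $\cQ_p$ by a scalar of absolute value $\asymp R$ on $\fr_p$, and by its $(-m)$-th power on $q_p$. Let it act trivially at the other places. If $Q$ shows that a lattice is trapped, then $|DQ|_S\ll R^{1-m}$. So it suffices to check the hypothesis for $h(r)=Da_\T u(r)$ acting on forms. Note that $D^{-1}$ has norm $\ll R^m$ on every exterior power.

For $j=1$ and $w=Q$, the polynomials $\ell_r$ show that the supremum is
\[
\gg R^{-m}\prod_{p'}\max\big(\|Q\|_{p'},T_{p'}^2\Delta_{p'}(Q)\big)\ge R^{-m}\Theta(\T)\ge1.
\]
For $2\le j\le m-1$, no $j$-dimensional space of forms is invariant at any place. By Lemma \ref{expand} and compactness the supremum is $\gg R^{-m}|\T||w|_S\ge1$. For $j=m$, at the place $p$ the representation is the sum of $\bigwedge^m\fr_p$ and $q_p\wedge\bigwedge^{m-1}\fr_p\cong\fr_p^*$. The map $D$ expands the first summand and contracts the second by $R\le T_p$. So by Lemma \ref{expand} the supremum is $\gg|w|_S$. The case $j=m+1$ is trivial.
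\end{proof}

\section{Equidistribution property for individual points}

Call $\phi:\cO\times X\to\RR$ \emph{$K$-Lipschitz} if $|\phi|\le K$ and
\[
|\phi(r',gy)-\phi(r,y)|\le K\max_p\big(\|r'_p-r_p\|+\|g_p-1\|\big).
\]

\begin{theorem}\label{equi}
If $\phi$ is $K$-Lipschitz, then
\[
\EE\,\phi(r,y_\T)=\int_\cO\int_X\phi+O\big(K\Theta(\T)^{-c}\big).
\]
\end{theorem}

Fix a place $p$, and put $\Xi=\Xi(\T)=\min(T_p,\Theta(\T))$. For $g\in\SL_n(\QQ_S)$ call $q_p\circ g_p\in\cQ_p$ the \emph{Gram form} of $g$. We consider the following lower bound for the dimension of $y_\T$.
\begin{enumerate}
\item[$\mathrm P(\beta)$:] There is $c>0$ with the following property. For all $\T$ and $\Xi^{-c}\le\delta\le1$, and every union $E\subset\cQ_p$ of at most $\delta^{-\beta}$ balls of radius $\delta$, the probability that $y_\T$ has a lift with $\langle g\rangle\le\delta^{-c}$ and Gram form in $E$ is $\ll\delta^c$.
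\end{enumerate}

The three proofs below share some notation. Let $\lambda$ be a large scale at $p$, at most a small power of $\Xi$. Let $\T'$ be $\T$ with $T_p$ divided by $\lambda$. By \eqref{markov},
\[
y_\T=a_\lambda u(r)z,
\]
where now $a_\lambda u(r)$ acts only at $p$, and $r\in\cO_p$ is uniform and independent of $z$. The lattice $z$ is a translate of $y_{\T'}$ by a bounded element of $\mathsf H$, and $\Xi(\T')\ge\Xi\lambda^{-2}$. So \eqref{lift}, Lemma \ref{avoid} and $\mathrm P(\beta)$ apply to $z$.

Let $\eps>0$ be small. We write $A\la B$ for $A\ll\lambda^{C\eps}B$, with $C$ independent of $\eps$. A lift is \emph{short} if $\langle g\rangle\le\lambda^\eps$. The $p$-components of short lifts can be divided into $\la1$ \emph{classes}, such that $g_pg_p'^{-1}$ lies in a fixed small neighborhood of $1$ within each class. Finally, for given $g$ and $\gamma$,
\begin{equation}\label{onegamma}
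\mathrm{vol}\{r\in\cO_p:a_\lambda u(r)g\gamma\text{ is short}\}\la\lambda^{2-n},
\end{equation}
because two such parameters satisfy $\langle u(\hat\lambda(r-r'))\rangle\la1$.

\begin{lemma}\label{initial}
$\mathrm P(\beta)$ holds for some $\beta>0$.
\end{lemma}

\begin{proof}
Let $R=\lambda^{C_1}$ and $\delta\asymp\lambda^{-C_2}$, where $C_1$ is large and $C_2$ is large in terms of $C_1$. Outside an event of probability $O(\lambda^{-c\eps})$, the lattice $z$ has a short lift $g$ and is not $(p,R)$-trapped. Fix such a $z$, a ball $B\subset\cQ_p$ of radius $\delta$, and a class. Let $J$ be the set of $r$ for which some
\[
g_r=a_\lambda u(r)g\gamma_r,\qquad\gamma_r\in\Gamma,
\]
is short, lies in this class, and has Gram form in $B$. It suffices to prove that the measure $|J|$ is $\ll\lambda^{-c}$, with $c$ independent of $\eps$. We may assume that $|J|\ge\lambda^{-1/8}$.

Let $r,r'\in J$. By (D1), at the place $p$ we have
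\begin{equation}\label{return}
g\gamma_r\gamma_{r'}^{-1}g^{-1}=u(-r)\,a_\lambda^{-1}hs\,a_\lambda u(r'),
\end{equation}
with $h\in H$ close to $1$ and $\|s-1\|\la\delta$. At the other places $\gamma_r\gamma_{r'}^{-1}$ has norm $\la1$. So these elements satisfy $\langle\gamma_r\gamma_{r'}^{-1}\rangle\ll\lambda^C$, and they move the Gram form $A$ of $g$ by $O(\lambda^C\delta)$. Let $F$ be the space of rational forms fixed by all of them. By Lemma \ref{cramer}, $\dist(A,F_p)\ll\lambda^C\delta$, so $F\ne0$. If $\dim F=1$, then $F$ is spanned by an integral $Q$ of size $\ll\lambda^C$, and $\Delta_p(g\cdot Q)\ll\lambda^C\delta$. This would make $z$ trapped. So $\dim F\ge2$, and $g_p\cdot F_p$ contains a unit vector $w\in\fr_p$.

By \eqref{sublevel} we can fix $r'\in J$ with $|\ell_{r'}(w)|\gg|J|^4\ge\lambda^{-1/2}$. The element \eqref{return} fixes $w$, so $a_\lambda^{-1}ha_\lambda u(r')\cdot w$ is bounded. Write $h=u^-(\xi)\,l\,u(\zeta)$ with $\xi,\zeta$ small and $l$ a bounded element centralizing $a_\lambda$. Then $u^-(\hat\lambda\xi)\cdot w'$ is bounded, where $w'=l\,u(r'+\hat\lambda^{-1}\zeta)\cdot w$. The vector $w'$ is bounded, and its weight $2$ component $tx_1^2$ has $|t|\gg|J|^4$.

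The weight $1$ component of $u^-(\hat\lambda\xi)\cdot x_1^2$ is an injective linear function of $\hat\lambda\xi$. Therefore $\lambda\|\xi\|\ll|J|^{-4}$, and \eqref{return} has norm $\ll|J|^{-C}$. So $\gamma_r$ takes $\la|J|^{-C}$ values as $r$ runs over $J$. By \eqref{onegamma}, $|J|\la|J|^{-C}\lambda^{-1}$, as required.
\end{proof}

\begin{lemma}\label{increment}
If $0<\beta<m$ and $\mathrm P(\beta)$ holds, then $\mathrm P(\beta')$ holds for every $\beta'<\beta+\psi(\beta)/10$.
\end{lemma}

\begin{proof}
Let $\delta\asymp\lambda^{-10}$. Fix a small $\eps'>0$, and take $\eps$ small in terms of $\eps'$ and of the exponent in $\mathrm P(\beta)$. Choose a short lift $g$ of $z$, depending only on $z$, whenever one exists. Let $A$ be its Gram form.

For each $\rho\in b^\ZZ\cap[\lambda^{-12},\lambda^{-7}]$, at most $\rho^{-\beta}$ cubes of side $\rho$ contain $A$ with probability greater than $\rho^\beta$. By $\mathrm P(\beta)$ and \eqref{lift}, we may discard these cubes and the $z$ without a short lift, at a cost $O(\lambda^{-c\eps})$. Let $\nu$ be the law of $A$ restricted to the remaining event. Then $\nu(B(\cdot,\rho))\ll\rho^\beta$ in the above range. Put
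\[
\mathcal B(g,r)=\{A'\in\cQ_p:\|a_\lambda u(r)g_p\cdot(A'-A)\|\le\lambda^{3\eps}\delta\}.
\]
We claim that outside a further event of probability $O(\lambda^{-c})$,
\begin{equation}\label{good}
\nu(\mathcal B(g,r))\la\delta^\beta\lambda^{-\psi(\beta)+\eps'}.
\end{equation}

Let $\rho_0\asymp\lambda^{-8+6\eps}$, so that $\mathcal B(g,r)\subset B(A,\rho_0)$. Consider the event that $A$ lies in a given cube of side $\rho_0$ and $g$ in a given class. Fix one such lift $g_*$. On this event $g_p=hs\,g_{*p}$ by (D1), with $h\in H$ close to $1$ and $\|s-1\|\la\rho_0$.

Let $w(A')$ be the $\fr_p$-component of $g_{*p}\cdot A'$. Consider the forms $A'$ in the cube and its neighbors that have the same determinant as $q_p$. On this set $w$ is bi-Lipschitz with constant $\la1$. Let $\nu_*$ be the image under $w$ of the restriction of $\nu$ to this set. It is carried by a ball of some radius $\rho_1$ with $\rho_0\le\rho_1\la\rho_0$. It satisfies $\nu_*(B(\cdot,\rho))\la\rho^\beta$ for $\lambda^{-4}\rho_1\le\rho\le\rho_1$.

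Let $A'\in\mathcal B(g,r)$. Omitting $s$ changes $a_\lambda u(r)g_p\cdot(A'-A)$ by $\la\lambda^2\rho_0^2$, which is less than $\delta$. By (D2), $u(r)h=h^-u(r^*)$, and $a_\lambda h^-a_\lambda^{-1}$ is bounded. Taking $\fr_p$-components, we get
\[
\|a_\lambda u(r^*)\cdot(w(A')-w(A))\|\le\lambda^{-2}\rho_1 .
\]
Given $z$, the parameter $r^*$ has bounded density. So on our event the joint law of $(w(A),r^*)$ is at most a constant times $\nu_*\times dr$. Apply Proposition \ref{box}, with $\eps'$, to $\nu_*$ normalized and rescaled by $\rho_1$. It gives \eqref{good} outside a part of our event of probability $\ll\lambda^{-c(\eps')}\|\nu_*\|$. The masses $\|\nu_*\|$, summed over all cubes and classes, are $\la1$. This proves the claim.

Call $(z,r)$ \emph{good} if it has not been discarded and \eqref{good} holds. Fix a ball $B\subset\cQ_p$ of radius $\delta$. For $\gamma\in\Gamma$ let $E_\gamma$ be the event that $(z,r)$ is good, $g'=a_\lambda u(r)g\gamma$ is short, and its Gram form $A\circ\gamma$ lies in $B$. Suppose $E_\gamma$ contains a point $(z_0,r_0)$, with lift $g_0$. Then $A\in\mathcal B(g_0,r_0)$ throughout $E_\gamma$. By \eqref{good} and \eqref{onegamma},
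\[
\PP(E_\gamma)\la\delta^\beta\lambda^{-\psi(\beta)+\eps'}\lambda^{2-n}.
\]

Next we count the $\gamma$ with $E_\gamma\neq\emptyset$. Fix one short $g''$ with Gram form in $B$. By (D1), $g'_p=s'h'g''_p$, where $h'\in H$, $\langle h'\rangle\la1$ and $\|s'-1\|\la\delta$. Hence
\[
\gamma=\big[g_p^{-1}u(-r)\,a_\lambda^{-1}s'a_\lambda\big]\,a_\lambda^{-1}h'g''_p
\]
at the place $p$. The bracket has norm $\la1$, and so has $\gamma$ at the other places. The possible $h'$ lie in $\la1$ right translates of a small neighborhood $\mathcal U$ of $1$ in $H$. The set $a_\lambda^{-1}\mathcal Ua_\lambda$ consists of products of a bounded element with some $u^-(\xi)$, $\|\xi\|\le\lambda$. So it lies in $O(\lambda^{n-2})$ right translates of a bounded set. It follows that $\la\lambda^{n-2}$ elements $\gamma$ occur.

Thus the probability that $(z,r)$ is good and $y_\T$ has a short lift with Gram form in $B$ is $\la\delta^\beta\lambda^{-\psi(\beta)+\eps'}$. Summing over $\delta^{-\beta'}$ balls proves $\mathrm P(\beta')$.
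\end{proof}

Since $\psi$ is continuous and positive on $(0,m)$, the two lemmas show that $\mathrm P(\beta)$ holds for all $\beta<m$.

\begin{proof}[Proof of Theorem \ref{equi}]
We may assume $K=1$. Choose $p$ with $T_p$ maximal, so that $\Xi\ge\Theta(\T)^{1/(2|S|)}$. Let $\lambda$ be a sufficiently small power of $\Xi$, and let $\eta=\lambda^{-\eps}$. Divide $\cO$ into $\la1$ cubes of side $\asymp\eta$, with centers $r_j$. Put
\[
\phi_j=\phi(r_j,\cdot)-\int_X\phi(r_j,\cdot),\qquad\Phi_j(y)=\int_{\cO_p}\phi_j(a_\lambda u(r)y)\,dr .
\]
The cube containing the original parameter is determined by its leading digits. So the pair consisting of this cube and $z$ is independent of the last step. The error in the theorem is therefore
\[
\ll\eta+\PP(z\in Y),\qquad Y=\{y:\max_j|\Phi_j(y)|>C_3\eta\},
\]
where $C_3$ is a large constant.

By strong approximation, $\SL_n(\QQ_p)$ has no nonzero invariant vector in $L^2_0(X)$. Since $n\ge3$, the matrix coefficients of smooth vectors then decay like a fixed negative power of $\langle g\rangle$ \cite{Oh}. After smoothing, this gives $|\int\phi_j(gy)\phi_j(y)\,dy|\ll\langle g\rangle^{-c}$ for $g\in\SL_n(\QQ_p)$. Taking $g=u(\hat\lambda(r-r'))$ and integrating, we get $\|\Phi_j\|_2^2\ll\lambda^{-c_0}$ for some $c_0>0$. So $Y^+=\{\max_j|\Phi_j|>\eta\}$ has measure $\la\lambda^{-c_0}$.

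Let $\mathcal P$ be the set of $g$ such that $\|g_{p'}-1\|\le\eta$ for $p'\ne p$, and $g_p=hs$ with $h\in H$, $\|h-1\|\le\eta$ and $\|s-1\|\le\lambda^{-2-3\eps}$. Its Haar measure is $\gtrapprox\lambda^{-2m}$. By (D2) and the Lipschitz property, $\Phi_j(gy)=\Phi_j(y)+O(\eta)$ for $g\in\mathcal P$. Hence $\mathcal PY\subset Y^+$.

Take a maximal family of short lifts $g_i$ of points of $Y$ whose Gram forms are $\lambda^{-2}$-separated. The sets $\mathcal Pg_i$ are disjoint. Their union maps to $Y^+$ with multiplicity $\la1$. So the family has $\la\lambda^{2m-c_0}$ members. Now $\mathrm P(m-c_0/4)$ with $\delta=\lambda^{-2}$, together with \eqref{lift}, gives $\PP(z\in Y)\ll\lambda^{-c\eps}$.
\end{proof}

\section{Excursions into the cusp}

For $z\in X$ and a tuple of scales $\sL$, define $\Theta(z,\sL)$ and $\cE(z,\sL,R)$ as in the introduction, with $z$ in place of $\ZZ_S^n$ and $\cQ(z)$ in place of the integral forms. We identify the rational subspaces of $y_\T$ and $z_\T$ with subspaces of $\QQ^n$ by means of $a_\T u(r)$ and $a_\T u(\bar r)$. The quantities $d$ and $\theta_p$ are computed in the lattice under discussion. In the next two lemmas $\q$ is exceptional and $R$ is large.

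\begin{lemma}\label{four}
There is $C_4$ such that, if $\alpha(z)\le R$ and $\Theta(z,\sL)\ge R^{C_4}$, then $\cE(z,\sL,R)$ has at most four members of each dimension.
\end{lemma}

\begin{proof}
Take a lift with $\langle g\rangle\ll R^C$, and put $A_p=q_p\circ g_p$. Suppose that $gW_1,\dots,gW_5$ are members of dimension $n-2$. Each $W_k\subset\QQ^n$ has an integral basis of size $\ll R^C$. Let $F$ be the space of rational forms vanishing on all $W_k$. By Lemma \ref{cramer},
\[
\dist(A_p,F_p)\ll R^CL_p^{-2}\qquad\text{for all }p\in S.
\]
Since $\Theta(z,\sL)\ll R^C|\sL|^2$, the largest $L_p$ exceeds a large power of $R$. At that place $F_p$ contains a nondegenerate form. By B\'ezout's theorem, the intersection of a nondegenerate quadric with a different quadric contains at most four subspaces of codimension $2$. So $F$ is a line, spanned by a nondegenerate integral $Q$ of size $\ll R^C$. Then $\Delta_p(g\cdot Q)\ll R^CL_p^{-2}$ for all $p$. Hence $\Theta(z,\sL)\ll R^C$, a contradiction.

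For five planes with $n=3$, apply this argument to their annihilators and the dual forms of the $A_p$. The adjugate of the resulting form $Q$ gives the same contradiction.
\end{proof}

\begin{lemma}\label{rare}
There is $C_5\ge50$ with the following property. Let $\T'\le\T$ and $\sL=\T/\T'$, and suppose $R^{C_5}\le\min(|\sL|,\Theta(\T))$. Then outside an event of probability $O(R^{-c})$,
\[
\cE(z_{\T'},\sL,R)\subset\cE(\T,R^{50}).
\]
\end{lemma}

\begin{proof}
If $\T''\le\T'$ and $|\T'/\T''|\ll R^{10}$, then
\begin{equation}\label{back}
\cE(z_{\T'},\sL,R)\subset\cE(z_{\T''},\T/\T'',R^{50}).
\end{equation}
Indeed, going back changes $d$ by a factor $O(R^{10})$, and each of $\theta_p$ and $L_p^2$ by a factor $O(R^{20})$. This proves the lemma when $|\T'|\le R^{10}$. Otherwise choose $\T''$ with $|\T'/\T''|\asymp R^{10}$, and put $R_1=R^{50C_4}$.

We first show that $\Theta(z_{\T''},\T/\T'')\le R_1$ has probability $\ll R^{-c}$. Choose $p$ with $L_p$ maximal, and let $\T^*$ be $\T$ with $T_p$ divided by a scale $\asymp R_1^{m+1}$. For large $C_5$ we have $\T^*\ge\T'$. If a form $Q$ witnesses the inequality, then its image $Q^*\in\cQ(y_{\T^*})$ satisfies
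\[
|Q^*|_S\ll R_1,\qquad\Delta_p(Q^*)\prod_{p'\ne p}\|Q^*\|_{p'}\ll R_1^{-2m-1}.
\]
So $y_{\T^*}$ is $(p,R_1^2)$-trapped. For large $C_5$, Lemma \ref{avoid} applies and gives the required bound.

By Lemma \ref{moment} we may also assume $\alpha(z_{\T''})\le R$. Then by Lemma \ref{four} the right side of \eqref{back} has at most eight members, each of covolume at least $1/R$ in $z_{\T''}$. Apply Lemma \ref{contract} with $s=3/4$ at every place. It shows that a given member has covolume at most $R$ in $z_{\T'}$ with conditional probability $\ll R^{3/2}R^{-10/4}=R^{-1}$. So with the required probability the left side of \eqref{back} is empty.
\end{proof}

Let $\hat\alpha_R$ be the maximum of $1/d(W)$ over the rational subspaces $W\notin\cE(\T,R)$ of $y_\T$.

\begin{proposition}\label{cusp}
We have $\EE\,\alpha(y_\T)\ll\Lambda(\T)$. For $1\le R\le\Theta(\T)$,
\[
\EE\big[\hat\alpha_R\one_{\hat\alpha_R>R}\big]\ll\Lambda(\T)R^{-c}.
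\]
\end{proposition}

\begin{proof}
For non-exceptional $\q$ this follows from Lemma \ref{moment}. Let $\q$ be exceptional. Join $(1,\dots,1)=\T^0\le\dots\le\T^J=\T$ by steps that multiply one coordinate by its base $b$. Then $J\ll\log(2|\T|)$. Write $z_j=z_{\T^j}$ and $\sL^j=\T/\T^j$, and let $d_j$ be the covolume in $z_j$. We may work with $z_J$ in place of $y_\T$.

Fix a dimension $0<i<n$. Let $W_j$ be an $i$-dimensional subspace of least covolume in $z_j$, and put
\[
\sigma_j=\max_{k\ge1}\big(\alpha_{i-k}(z_j)\alpha_{i+k}(z_j)\big)^{1/2}.
\]
By (L1), every other $i$-dimensional $W$ has $1/d_j(W)\le\sigma_j$. Call $j$ a \emph{switch} if $j=0$ or $W_j\ne W_{j-1}$. The steps are bounded, so $1/d_j(W_j)\ll\sigma_j$ at a switch. Every $i$-dimensional $W$ either has $1/d_J(W)\le\sigma_J$ or equals $W_j$ for some switch $j$. At a switch, Lemma \ref{contract} and \eqref{markov} give, for $1\le s\le2$,
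\begin{equation}\label{switch}
\EE\big[d_J(W_j)^{-s}\mid z_0,\dots,z_j\big]\ll\sigma_j^s\,|\sL^j|^{s-1}\prod_p\big(1+(L^j_p)^2\theta_p(W_j)\big)^{-c},
\end{equation}
where $\theta_p$ is computed in $z_j$.

Let $s>1$ be close to $1$. If $n=4$ and $i=1,3$, then $\theta_p=1$ and $\sigma_j\le\alpha(z_j)^{1/2}$. Summing \eqref{switch} over $j$ and using Lemma \ref{moment}, we get $\EE\,\alpha_i(z_J)^s\ll1$, uniformly in $\T$. This settles these dimensions.

In the remaining cases $W_j$ is critical. We have $\sigma_j\le\alpha(z_j)^{1/2}$ if $n=3$, and $\sigma_j\ll(\alpha_1(z_j)\alpha_3(z_j))^{1/2}$ if $n=4$. In both cases $\EE\,\sigma_j^s\ll1$. Summing \eqref{switch} with exponent $1$ now proves the first assertion.

For the second we may assume that $R$ is large. Since $\EE[\sigma_J\one_{\sigma_J\gg R}]\ll R^{-c}$, it suffices to bound, for each $j$, the expectation of $1/d_J(W_j)$ on the event that
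\[
j\text{ is a switch},\qquad W_j\notin\cE(\T,R),\qquad d_J(W_j)\ll1/R,
\]
by $O(R^{-c})$. Put $R_0=R^{1/(C_5+2)}$. By \eqref{switch} with exponent $1$, the part where $\sigma_j>R_0$ contributes $O(R^{-c})$. So does the part where $(L^j_p)^2\theta_p(W_j)>R_0$ for some $p$.

On the remaining part $W_j\in\cE(z_j,\sL^j,R_0)$, since $d_j(W_j)\ll1$. Also $d_J(W_j)\gg1/(R_0|\sL^j|)$, so this part is empty unless $|\sL^j|\gg R/R_0$. In that case Lemma \ref{rare} shows that
\[
W_j\in\cE(z_j,\sL^j,R_0)\setminus\cE(\T,R)
\]
has probability $\ll R^{-c}$. This event is determined by the first $j$ steps. So \eqref{switch} and H\"older's inequality finish the proof.
\end{proof}

\section{The proof of the main theorem}

For each nonzero $x\in\QQ_p^n$ there is a Witt basis in which $\|x'\|<|x_1|/4$. Indeed, choose $e_n$ not orthogonal to $x$, and then rescale $e_1$ and $e_n$. By compactness, finitely many such open cones cover $\QQ_p^n\setminus\{0\}$. Fix a subordinate Lipschitz partition of unity on the projective space. On the support of each piece we have $|x_1|\gg\|x\|$. The results above apply to each of the finitely many choices of bases.

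\begin{lemma}\label{upper}
Let $0<\rho_p\ll T_p$. The number of nonzero $x\in\ZZ_S^n$ with $\|x\|_p\le\rho_p$ and $|q_p(x)|_p\ll1$ for all $p$ is
\[
\ll\Lambda(\T)\prod_p\max(\rho_p,\rho_p^{n-2}).
\]
\end{lemma}

\begin{proof}
At each place, divide the ball into the core $\|x\|_p\le\min(1,\rho_p)$, for which we put $L_p=1$, and shells $\|x\|_p\asymp L_p$ with scales $1\le L_p\le\rho_p$. Divide each shell among the cones. For $x$ in a cone of a shell, the set of $r\in\cO_p$ with $\|x'+x_1r\|\le1$ has measure $\gg L_p^{2-n}$. For such $r$ the vector $a_{L_p}u(r)x$ is bounded, because its first coordinate is $\asymp1$ and its value under $q_p$ is bounded. In the core, $\|u(r)x\|_p\ll\min(1,\rho_p)$ for all $r$.

By (L3), a product of such pieces contains $\ll|\sL|^{n-2}\,\EE\,\alpha(y_\sL)\prod_p\min(1,\rho_p)$ of our points. Apply Proposition \ref{cusp} and sum over $\sL$.
\end{proof}

We also need a bound for volumes. The form $q_p$ is a submersion away from $0$, and $n\ge3$. So for $\rho>0$ and every interval $I\subset\QQ_p$,
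\begin{equation}\label{vol}
\mathrm{vol}\{\|x\|_p\le\rho:q_p(x)\in I\}\ll\rho^{n-2}\,\mathrm{vol}(I).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
For bounded $R$ the formula follows from Lemma \ref{upper} and \eqref{vol}. So let $R$ be large, and write $\cE=\cE(\T,R)$. Round $T_\infty$ down to a power of $2$, and absorb the factor into $\Omega_\infty$. This changes $\Theta$ by a bounded factor. With the new $\T$ we have
\[
\cE(\T,R_0)\subset\cE\subset\cE(\T,R),\qquad R_0=R^{1/2}.
\]
Lemma \ref{four} now gives the bound on the number of members of $\cE$. Put $\Theta=\Theta(\T)$, $\Lambda=\Lambda(\T)$ and $\eta=R^{-\eps}$, where $\eps>0$ is a small exponent. The exponents $c,C$ below do not depend on $\eps$.

\emph{Smoothing.} By Lemma \ref{upper} and \eqref{vol}, the region where $\|x\|_p\le\eta T_p$ for some $p$ contributes $O(\Lambda\eta|\T|^{n-2})$ to the count and to the volume. Outside it, we bound the indicator function of $\{x\in\T\Omega:\q(x)\in\I\}$ from above and below by functions
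\[
F(x)=\prod_p\omega_p(\hat T_p^{-1}x_p)\,\chi_p(q_p(x_p)).
\]
Here $\omega_p$ and $\chi_p$ take values in $[0,1]$, have bounded support and Lipschitz constant $O(1/\eta)$, and $\omega_p$ vanishes on a ball of radius $\asymp\eta$ about $0$. The lower bound vanishes on the excluded region.

We can arrange that $\int F=\VT(\T,\I)+O(\eta|\T|^{n-2})$. To see this, replace $\Omega_\infty$ by $(1\pm\eta)\Omega_\infty$ and move the ends of the real interval by $\eta$. Replace a $p$-adic interval of radius less than $\eta$ by a ball of radius $\asymp\eta$, or by the empty set. By scaling, the dilation of $\Omega_\infty$ amounts to a change of the real interval and a factor $(1\pm\eta)^n$. So \eqref{vol} bounds all the errors.

Multiply $F$ by a piece of the partition of unity at each place. It now suffices to estimate the sum of the resulting function, again called $F$, over the nonzero $x\in\ZZ_S^n$ outside the members of $\cE$.

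\emph{Unfolding.} Let $\varphi_p\ge0$ be a function on $\QQ_p^{n-2}$ with $\int\varphi_p\,dr=1$, supported in the ball of radius $\eta^2$, and with Lipschitz constant $O(\eta^{-C})$. Define
\[
f_r(v)=F\big(u(-r)a_\T^{-1}v\big)\prod_p\varphi_p(v'_p)\,|v_{p,1}|_p^{n-2}.
\]
On the support of $F$ we have $\|x'\|\le|x_1|/4$ and $|x_1|\gg\eta$ at each place. So the function $r\mapsto\varphi_p(x'+x_1r)$ is supported in $\cO_p$, and
\begin{equation}\label{unfold}
F(x)=|\T|^{n-2}\int_\cO f_r(a_\T u(r)x)\,dr,\qquad\int F=|\T|^{n-2}\int_\cO\int f_r(v)\,dv\,dr .
\end{equation}
On the support of $f_r$ we have $\eta\ll|v_1|\ll1$, $\|v'\|\le1$ and $|q_p(v)|\ll1$, hence $\|v\|_p\ll1/\eta$. Moreover,
\[
\hat T_p^{-1}a_{T_p}^{-1}v=(v_1,\ \hat T_p^{-1}v',\ \hat T_p^{-2}v_n).
\]
So $f_r(v)$ is bounded and Lipschitz in $(r,v)$ with constant $O(\eta^{-C})$, uniformly in $\T$.

Let $f^*$ be the sum of $f_r(a_\T u(r)x)$ over the nonzero $x\in\ZZ_S^n$ outside the members of $\cE$. By \eqref{unfold}, we must compare $\EE f^*$ with $\iint f_r$. Let $\tau:X\to[0,1]$ be a Lipschitz function of $\alpha/R$, equal to $1$ where $\alpha\le R$ and to $0$ where $\alpha\ge2R$.

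\emph{The main term.} By (L2), the function $\tau(y)\tilde f_r(y)$ is $O(\eta^{-C}R)$-Lipschitz. Theorem \ref{equi} and (L4) give
\[
\EE\big[\tau(y_\T)\tilde f_r(y_\T)\big]=\iint f_r+O\big(\eta^{-C}(R\Theta^{-c}+R^{-1})\big).
\]

\emph{The members of $\cE$.} Let $W\in\cE$, and choose $p$ with $T_p$ maximal. If $f_r(a_\T u(r)x)\ne0$ for some $x\in W$, then at this place $u(-r)e_1$ lies within $O(\eta^{-C}/T_p)$ of $W$. A unit linear form vanishing on $W$, evaluated at $u(-r)e_1$, is a polynomial in $r$ of degree at most $2$ and norm $\gg1$. So by \eqref{sublevel} this event has probability $\ll\eta^{-C}T_p^{-1/2}\ll\eta^{-C}\Theta^{-c}$. Hence
\[
\EE\big[\tau(y_\T)(\tilde f_r(y_\T)-f^*)\big]\ll\eta^{-C}R\,\Theta^{-c}.
\]

\emph{The cusp.} Suppose that $\alpha(y_\T)>R$. Let $W$ be spanned by the vectors of $y_\T$ in a ball of radius $O(1/\eta)$ that contains the support of $f_r$. By (L2), $1/d(W)\gg\eta^CR$, which exceeds $R_0$ for small $\eps$. If $W\in\cE$, then $f^*=0$. Otherwise $f^*\ll\eta^{-C}/d(W)\le\eta^{-C}\hat\alpha_{R_0}$. By Proposition \ref{cusp},
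\[
\EE\big[(1-\tau(y_\T))f^*\big]\ll\eta^{-C}\Lambda R^{-c}.
\]

Altogether,
\[
|\NT_R(\T,\I)-\VT(\T,\I)|\ll1+\Lambda|\T|^{n-2}\big(\eta+\eta^{-C}R^{-c}+\eta^{-C}R\,\Theta^{-c}\big).
\]
Choose $\eps$ small and then $\kappa$ small. Since $R\ll\Theta^\kappa\le|\T|^{2\kappa}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $Q$ be a primitive form attaining $\Theta=\Theta(\T)$, and put $M_p=\max(\|Q\|_p,T_p^2\Delta_p(Q))$. Then $M_p\ge1$ and $\prod_pM_p=\Theta$. Write $Q=t_pq_p+E_p$ with $\|E_p\|_p=\Delta_p(Q)$. Consider $x\in\ZZ_S^n$ with $\|x\|_p\ll T_p$ and $|q_p(x)|_p\le1$ for all $p$. It satisfies $|Q(x)|_p\ll M_p$. So $Q(x)\in\ZZ_S$ takes only $O(\Theta)$ values.

Choose $p$ with $T_p$ maximal. Then $\Delta_p(Q)\le\Theta/T_p^2$ is small, so $|t_p|_p\gg1$. Let $K$ be a large constant, and obtain $\T'$ from $\T$ by replacing $T_p$ with $T'_p\asymp T_p/(K\Theta)$. If $x$ as above lies in $\T'\Omega$, then
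\[
|q_p(x)-Q(x)/t_p|_p\ll1/(K^2\Theta).
\]
Divide the unit ball of $\QQ_p$ into $\asymp K\Theta$ equal intervals. The values $q_p(x)$ meet only $O(\Theta)$ of them, so they miss one. Take it as the $p$-component of $\I$, and take unit balls at the other places. Then $\NT(\T',\I)=0$.

By hypothesis $T'_p$ is large. Each factor of $\Omega$ contains a neighborhood of a nonzero isotropic vector, and the form is a submersion there. Hence $\VT(\T',\I)\gg|\T'|^{n-2}/\Theta\gg|\T|^{n-2}\Theta^{1-n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) For primitive $Q$ and any $p$, the product defining $\Theta$ is at least
\[
\max\big(\|Q\|_\infty,T_p^2\Delta_p(Q)\big)\gg T_p^{2/(M+1)}.
\]
Taking $T_p$ maximal, we see that $\Theta(\T)$ is $\gg$ a fixed positive power of $|\T|$. Now apply Theorem \ref{main}.

(2) For every $M$ there are arbitrarily large $K$ and nonzero integral $Q$ with $\|Q\|_\infty\le K$ and $\Delta_p(Q)\le K^{-2M}$. Take $T_p\asymp K^M$, and take the other components of $\T$ equal to $1$. Then $\Theta(\T)\ll K$. Proposition \ref{lower}, with $M$ large, gives the assertion.

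(3) In both cases there is $M$ such that $\Delta_p(Q)\gg\|Q\|_\infty^{-M}$ and $\theta_p(W)\gg d(W)^{-M}$ for all $p$, all nonzero integral $Q$ and all critical rational $W$. In the first case this follows from \eqref{sublevel} and the Borel--Cantelli lemma, and in the second from Liouville's inequality. The conditions are invariant under scaling of the $q_p$, so in the first case they also hold for almost every form of a given discriminant. At a place with $T_p$ maximal, a member of $\cE(\T,R)$ would give $T_p^2\ll R^{M+1}$. For small $\sigma$ and large $|\T|$ this is impossible. So $\cE(\T,R)$ is empty, and (1) applies.
\end{proof}

\end{document}
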